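\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathcal P}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Cstar}{\mathrm C^*}
\newcommand{\OCA}{\mathrm{OCA}}
\newcommand{\MA}{\mathrm{MA}_{\aleph_1}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\tp}{\mathrm t}
\newcommand{\sg}{\mathrm s}
\newcommand{\e}{\varepsilon}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
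\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{definitioni}[theoremi]{Definition}
\numberwithin{equation}{section}

\title{Forcing axioms and linear maps between coronas of $\Cstar$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Open Colouring Axiom, we show that every bounded linear map between coronas of separable $\Cstar$-algebras is, in exactly one way, the sum of a topologically trivial map and a map which fixes no copy of $\ell_\infty/c_0$. Consequently, two such coronas which are isomorphic as Banach spaces are isomorphic by a topologically trivial map, and all surjective linear isometries between them are topologically trivial.
\end{abstract}
\maketitle

\section{Introduction}

Whether the Calkin algebra $\Q(H)$ has an outer automorphism cannot be decided in $\ZFC$. Phillips and Weaver (\cite{PW}) built one from the Continuum Hypothesis $\CH$, and Farah (\cite{FC}) proved that there is none under Todor\v cevi\'c's Open Colouring Axiom $\OCA$. The model for Farah's theorem was the work of Shelah (\cite{Sh}) and Veli\v ckovi\'c (\cite{Ve}) on $\PP(\NN)/\mathrm{Fin}$. Coskey and Farah (\cite{CF}) conjectured that forcing axioms have the same effect on the corona $\Q(A)=\M(A)/A$ of every separable $\Cstar$-algebra. Their notion of triviality makes sense for linear maps. We write $\pi$ for all quotient maps onto coronas.

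\begin{definitioni}
Let $A$ and $B$ be separable $\Cstar$-algebras. A bounded linear map $T\colon\Q(A)\to\Q(B)$ is \emph{topologically trivial} if its graph
\[
\Gamma_T=\{(x,y)\in\M(A)\times\M(B)\mid T(\pi(x))=\pi(y)\}
\]
is Borel, on bounded sets, in the product of the strict topologies.
\end{definitioni}

McKenney and Vignati (\cite{MV}) proved from $\OCA$ and Martin's Axiom $\MA$ that all $^*$-isomorphisms $\Q(A)\to\Q(B)$ are topologically trivial, provided that $A$ and $B$ have increasing approximate identities of projections and $A$ has the metric approximation property. Vignati (\cite{Vi}) removed the hypotheses on $A$ and $B$, and Vignati and Yilmaz (\cite{VY}) treated $^*$-homomorphisms. For $\PP(\NN)/\mathrm{Fin}$, De Bondt, Farah and Vignati (\cite{DFV}) showed that $\OCA$ alone suffices. Topological triviality cannot in general be upgraded to algebraic triviality (\cite{AFT}).

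All these results rely on multiplicativity. It is used to recover the value of a map on a piece of $x$ by cutting down its value on $x$. The lifting theorem \cite[Theorem~4.5]{MV} concerns linear maps, but it takes the existence of such cutdowns as a hypothesis, called preservation of the coordinate structure. Without this hypothesis, the closest results we know of concern $\ell_\infty/c_0$. Koszmider and Rodr\'iguez-Porras (\cite{KRP}) showed under $\OCA$ and Martin's Axiom that the Banach space automorphisms of $\ell_\infty/c_0$ which have no `fountains', or no `funnels', are somewhere trivial. Dow (\cite{Dow}) used the Proper Forcing Axiom to rule out certain linear extension operators on $\beta\NN\setminus\NN$.

We drop multiplicativity altogether, for all separable $\Cstar$-algebras. An operator \emph{fixes a copy} of a Banach space $E$ if it is bounded below on a subspace isomorphic to $E$.

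\begin{theoremi}\label{main}
Assume $\OCA$. Let $A$ and $B$ be separable $\Cstar$-algebras and let $T\colon\Q(A)\to\Q(B)$ be bounded and linear. There is a unique decomposition
\[
T=T_\tp+T_\sg
\]
into bounded linear maps such that $T_\tp$ is topologically trivial and $T_\sg$ fixes no copy of $\ell_\infty/c_0$. Moreover,
\begin{enumerate}
\item\label{m1} the map $T\mapsto T_\tp$ is linear, and $(ST)_\tp=S_\tp T_\tp$;
\item\label{m2} if $c\norm\xi\le\norm{T\xi}\le C\norm\xi$ for all $\xi$, then $T_\tp$ satisfies the same inequalities;
\item\label{m3} if $T$ is a surjective isometry, then $T=T_\tp$.
\end{enumerate}
\end{theoremi}

Since $^*$-isomorphisms are isometric, \eqref{m3} contains the theorems of \cite{MV} and \cite{Vi} quoted above, and it fails under $\CH$ by \cite{PW}. The summand $T_\sg$ cannot be avoided, even for Banach space automorphisms close to the identity. Indeed, if $A$ is nonunital then $\Q(A)$ contains a copy of $\ell_\infty/c_0$, so there are $2^{\mathfrak c}$ automorphisms $\xi\mapsto\xi+\varphi(\xi)1$ with $\varphi$ a functional of small norm. Only $\mathfrak c$ of them can have a Borel graph. What survives is the following.

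\begin{corollaryi}\label{iso}
Assume $\OCA$, and let $A$ and $B$ be separable $\Cstar$-algebras. If there is a Banach space isomorphism, or an isomorphic embedding, $\Q(A)\to\Q(B)$, then there is a topologically trivial one with no larger distortion. The same holds in the category of operator spaces.
\end{corollaryi}

Under the axioms used in \cite{MV} the second summand is smaller still, and we obtain a version of \cite[Theorem~4.5]{MV} with no coordinate structure and no restriction to finite dimension. An ideal on $\NN$ is \emph{ccc/Fin} if it meets every uncountable almost disjoint family.

\begin{theoremi}\label{mainMA}
Assume $\OCA$ and $\MA$.
\begin{enumerate}
\item In Theorem~\ref{main}, $T_\sg$ fixes no copy of $c_0(\omega_1)$.
\item Let $E_n$ be separable Banach spaces, $B$ a separable $\Cstar$-algebra, and $T\colon\prod E_n/\bigoplus E_n\to\Q(B)$ a bounded linear map. There are a bounded linear map $T_\tp$ with Borel graph and a ccc/Fin ideal $\mathcal I$ such that $T$ and $T_\tp$ agree on all elements supported on a set in $\mathcal I$.
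\end{enumerate}
\end{theoremi}

We also tell apart some familiar coronas by their linear structure alone. Under $\CH$ each of the spaces below embeds isometrically into $\ell_\infty/c_0$, by Parovi\v cenko's theorem, and hence into each of the others. For earlier consistency results on subspaces of $\ell_\infty/c_0$, see \cite{BK}.

\begin{corollaryi}\label{nonemb}
Assume $\OCA$. As a Banach space, $\Q(H)$ does not embed into $\prod M_n/\bigoplus M_n$, and neither $\Q(C_0(\RR))$ nor $\Q(C([0,1])\otimes\mathcal K(H))$ embeds into $\Q(H)$.
\end{corollaryi}

Our substitute for cutdowns comes from the norm. If a coordinate of $Ts$ is close to $\norm T$, then that coordinate hardly sees vectors supported away from $s$. On such coordinates an argument of Veli\v ckovi\'c's type gives Borel approximations to $T$, and the Kalton--Roberts theorem makes them linear. Subtracting a small multiple of the result lowers the norm by a fixed factor, and we iterate. This handles $T$ along a single sequence in $A$ tending strictly to $0$. Two further colourings assemble the information from all such sequences into one asymptotically linear function $h\colon A\to B$. The map $T_\tp$ is obtained by summing the values of $h$ on the increments of a fast strictly convergent sequence. The use of treelike families, and the passage from countably many approximate lifts to one, follow \cite{Ve}, \cite[\S3]{FA} and \cite{MV}. The two colourings adapt arguments of \cite{DFV} and \cite[\S8]{To}.

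Preliminaries are in \S\ref{s:prel}, and \S\ref{s:shadow} introduces shadows, our means of describing the trivial part of an operator. In \S\ref{s:I} we state the lifting theorem and reduce it to a local statement, which is proved in \S\ref{s:II}. The results above are derived in \S\ref{s:dec}--\S\ref{s:emb}, and \S\ref{s:open} lists what remains open.

\section{Preliminaries}\label{s:prel}

\subsection{Descriptive set theory and set functions}
We use Souslin's theorem, the Jankov--von Neumann uniformization theorem, the Kuratowski--Ulam theorem and the topological zero--one law as in \cite{Ke}. The following fact is due to Jalali-Naini and Talagrand; see \cite[\S3.10]{FA}.

\begin{proposition}\label{tal}
If the sets $Y_n$ are finite and $\G\subseteq\prod Y_n$ is comeager, there are a partition of $\NN$ into finite intervals $I_l$ and $t_l\in\prod_{n\in I_l}Y_n$ such that $\G$ contains every point extending infinitely many $t_l$.\qed
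\end{proposition}

\begin{theorem}[Kalton--Roberts, \cite{KR}]\label{KR}
Let $S$ be finite and let $g\colon\PP(S)\to\RR$ satisfy $g(\emptyset)=0$ and $|g(u\cup v)-g(u)-g(v)|\le\delta$ for disjoint $u$ and $v$. Then there is an additive $\lambda\colon\PP(S)\to\RR$ with $|g-\lambda|\le45\delta$.\qed
\end{theorem}

\subsection{Forcing axioms}
$\OCA$ says that if $Y$ is a separable metric space and $G\subseteq[Y]^2$ is open, then either there is an uncountable $Y'\subseteq Y$ with $[Y']^2\subseteq G$, or $Y$ is covered by countably many sets $Y_n$ with $[Y_n]^2\cap G=\emptyset$. It implies $\mathfrak b>\aleph_1$ (\cite{To}). The next lemma is the principle $\OCA^\#$ of \cite{DFV}, whose proof adapts \cite{Mo}. We recall the argument. By $z\wedge z'$ we denote the longest common initial segment of distinct $z,z'\in2^\NN$.

\begin{lemma}\label{sharp}
Assume $\OCA$. Let $Y$ be a separable metric space and let $\V_n$ be nonempty countable families of open subsets of $[Y]^2$ with $\bigcup\V_{n+1}\subseteq\bigcup\V_n$. Then one of the following holds.
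\begin{enumerate}
\item[(a)] $Y=\bigcup Y_n$, where $[Y_n]^2\cap\bigcup\V_n=\emptyset$.
\item[(b)] There are an uncountable $Z\subseteq2^\NN$, distinct points $y_z\in Y$ for $z\in Z$, and sets $G_\sigma\in\V_{|\sigma|}$, such that $\{y_z,y_{z'}\}\in G_{z\wedge z'}$ for distinct $z,z'\in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Join $(z,\mu,y)$ and $(z',\mu',y')$ in $2^\NN\times\prod\V_n\times Y$ if $z\ne z'$, $y\neq y'$ and $\{y,y'\}\in\mu(n)=\mu'(n)$ for $n=|z\wedge z'|$. This graph is open, and an uncountable complete subgraph gives (b). Otherwise the space is a union of independent sets $W_m$. For $\sigma\in2^n$ and $\tau\in\prod_{i<n}\V_i$, let $Y_{m,\sigma,\tau}$ be the set of $y$ whose section of $W_m$ is dense in the basic open set given by $(\sigma,\tau)$. By the Baire category theorem these sets cover $Y$. If two points of $Y_{m,\sigma,\tau}$ formed a pair in some $G\in\V_n$, extending $(\sigma0,\tau G)$ and $(\sigma1,\tau G)$ would produce an edge in $W_m$. Reindexing gives (a).
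\end{proof}

\subsection{$\Cstar$-algebras}
From now on $\Cstar$-algebras are separable and nonunital. Each comes with an approximate identity of positive contractions $(e_n)$ such that $e_0=0$ and $e_{n+1}e_n=e_n$. The norm
\[
p(x)=\sum_n2^{-n}(\norm{e_nx}+\norm{xe_n})
\]
induces the strict topology on bounded subsets of $\M(A)$, and makes closed balls Polish. The operator norm is strictly lower semicontinuous and $\norm{\pi(x)}=\lim\norm{(1-e_n)x}$. In particular $A$ is a Borel subset of $\M(A)$, and its norm and strict Borel structures agree.

To treat coronas and reduced products together, we fix the following.

\begin{notation}\label{not}
$X_0$ is a closed subspace of $A$ with $e_nX_0\subseteq X_0$ for all $n$, and $X=\{x\in\M(A)\mid\forall n\ e_nx\in X_0\}$. An \emph{operator} is a bounded linear map $T\colon\pi(X)\to\Q(B)$. We write $Tx$ for $T(\pi(x))$.
\end{notation}

The main case is $X_0=A$ and $X=\M(A)$. If $E_n$ are separable Banach spaces, we embed them into $C([0,1])$ and take $A=\bigoplus C([0,1])$ and $X_0=\bigoplus E_n$. Then $X=\prod E_n$.

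An operator with analytic graph is topologically trivial, because $(x,y)\notin\Gamma_T$ if and only if there is $y'$ with $(x,y')\in\Gamma_T$ and $y-y'\notin B$. Hence linear combinations and compositions of topologically trivial operators are topologically trivial.

A \emph{null sequence} in $A$ is a bounded sequence of elements of $A$ tending strictly to $0$. It is \emph{summable} if there is $C$ such that for all bounded real $t=(t_i)$ the series $\sum t_iv_i$ converges strictly, with partial sums bounded by $C\norm t$. Strict sums of elements of $X_0$ belong to $X$.

\begin{lemma}\label{blocks}
Let $(v_i)$ be a null sequence in $A$.
\begin{enumerate}
\item\label{b1} There is a partition of $\NN$ into finite intervals $J_l$ such that $(v_i)_{i\in a}$ is summable whenever $a$ meets each $J_l$ at most once.
\item\label{b2} Every infinite set has an infinite subset $a$ such that $(v_i)_{i\in a}$ is summable and $\norm{\pi(\sum_{i\in a}t_iv_i)}=\limsup_{i\in a}\norm{t_iv_i}$ for all bounded $t$.
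\end{enumerate}
\end{lemma}
\begin{proof}
Choose increasing sequences $k_l$ and $m_l$, starting at $0$, such that $\norm{e_{m_l}v_i}$ and $\norm{v_ie_{m_l}}$ are at most $2^{-l}$ for $i\ge k_{l+1}$, while $\norm{(1-e_{m_{l+1}})v_i}$ and $\norm{v_i(1-e_{m_{l+1}})}$ are at most $2^{-l}$ for $i<k_{l+1}$. Let $J_l=[k_l,k_{l+1})$ and, for $l\geq1$, let $f_l=e_{m_{l+1}}-e_{m_{l-1}}$. Then $\norm{v_i-f_lv_if_l}\le6\cdot2^{-l}$ for $i\in J_l$, and $f_lf_{l'}=0$ if $|l-l'|\ge3$. Both statements follow. In \eqref{b2} we use intervals whose indices are at least $3$ apart.
\end{proof}

\section{Shadows}\label{s:shadow}

This section uses only $\ZFC$. We work in the setting of Notation~\ref{not}.

\begin{definition}
Let $(v_i)_{i\in a}$ be a null sequence in $X_0$. A null sequence $(w_i)_{i\in a}$ in $B$ is a \emph{$T$-shadow} of it if every infinite subset of $a$ has an infinite subset $L$ on which both sequences are summable and
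\[
T\Big(\sum_{i\in I}v_i\Big)=\pi\Big(\sum_{i\in I}w_i\Big)\quad\text{for all }I\subseteq L.
\]
An operator $S$ is \emph{singular} if the zero sequence is an $S$-shadow of every null sequence in $X_0$.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item\label{s1} Shadows respect subsequences, linear combinations of sequences, linear combinations and compositions of operators, and perturbations of either sequence which tend to $0$ in norm.
\item\label{s2} If every infinite subset of $a$ has an infinite subset on which $(w_i)$ is a shadow of $(v_i)$, then $(w_i)_{i\in a}$ is a shadow of $(v_i)_{i\in a}$.
\item\label{s3} If $c\norm\xi\le\norm{T\xi}\le C\norm\xi$ for all $\xi$, and $(w_i)$ is a $T$-shadow of $(v_i)$, then $c\norm{v_i}-o(1)\le\norm{w_i}\le C\norm{v_i}+o(1)$.
\item\label{s4} The difference of two $T$-shadows of one sequence tends to $0$ in norm.
\end{enumerate}
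\end{lemma}
\begin{proof}
\eqref{s1} and \eqref{s2} follow by passing to subsequences. For \eqref{s3}, pass to a subsequence on which $\norm{v_i}$ and $\norm{w_i}$ converge, and apply Lemma~\ref{blocks}\eqref{b2} to both. For \eqref{s4}, apply \eqref{s3} to the zero sequence.
\end{proof}

\begin{lemma}\label{borelshadow}
Let $(v_i)_{i\in a}$ be summable in $X_0$, and suppose that the set of $(I,y)\in\PP(a)\times\M(B)$ with $T(\sum_{i\in I}v_i)=\pi(y)$ is Borel. Then $(v_i)_{i\in a}$ has a $T$-shadow.
\end{lemma}
\begin{proof}
Let $\Theta\colon\PP(a)\to\M(B)$ be a bounded Baire-measurable uniformization of this set. For finite $E\subseteq a$, the function $\partial_E(I)=\Theta(I\triangle E)-\Theta(I)$ takes values in $B$. Fix a dense $G_\delta$ set $\G$, invariant under finite changes, on which $\Theta$ is strictly continuous and every $\partial_E$ is norm continuous. Fix $I^*\in\G$. Put $w_i=\partial_{\{i\}}(I^*)$ if $i\notin I^*$, and $w_i=-\partial_{\{i\}}(I^*)$ otherwise. This is a null sequence. For every finite $E$,
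\[
\norm{\partial_{\{i\}}(I^*\triangle E)-\partial_{\{i\}}(I^*)}=\norm{\partial_E(I^*\triangle\{i\})-\partial_E(I^*)}\to0\quad\text{as }i\to\infty.
\]
Inside a given infinite set choose $L=\{i_0<i_1<\cdots\}$, contained in $I^*$ or disjoint from it, such that this norm is below $2^{-j}$ when $i=i_j$ and $E\subseteq\{i_0,\dots,i_{j-1}\}$. Taking $L$ sparse, we also have that $(w_i)_{i\in L}$ is summable and $I^*\triangle I\in\G$ for all $I\subseteq L$. By telescoping and continuity, $\Theta(I^*\triangle I)-\Theta(I^*)$ equals $\pm\sum_{i\in I}w_i$ modulo $B$. Its image in $\Q(B)$ is $\pm T(\sum_{i\in I}v_i)$, with the same sign.
\end{proof}

\begin{lemma}\label{zero}
Let $S$ be singular and let $(v_i)_{i\in a}$ be summable in $X_0$. If $\mathcal Z=\{I\subseteq a\mid S(\sum_{i\in I}v_i)=0\}$ is Borel, then $a\in\mathcal Z$. In particular, a singular topologically trivial operator is zero.
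\end{lemma}
\begin{proof}
Given a comeager $\G\subseteq\PP(a)$, take finite sets $t_l$ as in Proposition~\ref{tal}. The elements $\sum_{i\in t_l}v_i$ form a null sequence, so some infinite union of the $t_l$ lies in $\mathcal Z\cap\G$. Thus $\mathcal Z$ is nonmeager. Being invariant under finite changes, it is comeager, so it contains a set together with its complement. Hence $a\in\mathcal Z$. For the last statement, take $v_n=(e_{n+1}-e_n)x$ for $x\in X$.
\end{proof}

\section{A lifting theorem I: Statements}\label{s:I}

\begin{theorem}\label{lifting}
Assume $\OCA$, and let $T$ be an operator as in Notation~\ref{not}. There is a Borel function $h\colon X_0\to B$ with $h(0)=0$ such that $(h(v_i))$ is a $T$-shadow of $(v_i)$ for every null sequence $(v_i)$ in $X_0$.
\end{theorem}

We deduce this from a local statement. Let $U$ be a countable set and let $\nu\colon U\to2^{<\NN}$ be finite-to-one. For a closed $K\subseteq2^\NN$ put
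\[
U_K=\{u\in U\mid\nu(u)\text{ is an initial segment of a point of }K\},
\]
and write $U_r$ for $U_{\{r\}}$. If $K$ and $K'$ are disjoint, then $U_K\cap U_{K'}$ is finite. The space $\ell_\infty(U)$ is taken over $\RR$.

\begin{proposition}\label{local}
Assume $\OCA$, and let $T\colon\ell_\infty(U)\to\Q(B)$ be bounded and real-linear. There is $r\in2^\NN$ such that $\{(a,y)\in\PP(U_r)\times\M(B)\mid T1_a=\pi(y)\}$ is Borel. If $\MA$ also holds, this is true for all but countably many $r$.
\end{proposition}

The proof is in \S\ref{s:II}.

\begin{lemma}\label{oneseq}
Assume $\OCA$. Every null sequence $(v_i)$ in $X_0$ has a $T$-shadow.
\end{lemma}
\begin{proof}
Take $J_l$ as in Lemma~\ref{blocks}, and let $\Sel$ be the compact space of sets meeting each $J_l$ at most once. Let $\mathcal A$ be the set of pairs $(a,w)$ such that $a\in\Sel$ is infinite and $w$ is a shadow of $(v_i)_{i\in a}$. Extending $w$ by zero, we view $\mathcal A$ as a subspace of $\Sel\times B^\NN$. Proposition~\ref{local} and Lemma~\ref{borelshadow} give:
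\begin{itemize}
\item[$(*)$] if $U\in\Sel$ and $\nu\colon U\to2^{<\NN}$ is finite-to-one, then some $U_r$ is finite or carries a shadow.
\end{itemize}
Suppose that $t_l$ are disjoint finite sets whose union is in $\Sel$. Placing $t_l$ at the $l$-th node of $2^{<\NN}$, we see that the union of some infinite subfamily is finite or carries a shadow. So every infinite set has an infinite subset carrying a shadow and, by Proposition~\ref{tal}, the projection of $\mathcal A$ to $\Sel$ is nonmeager.

Fix $\e>0$. A \emph{conflict} between $(a,w)$ and $(a',w')$ is an $i\in a\cap a'$ with $\norm{w_i-w'_i}>\e$. For finite $\rho\in\Sel$, let $G_\rho$ be the open set of pairs for which every $i\in\rho$ is a conflict. Apply Lemma~\ref{sharp} with $\V_n=\{G_\rho\mid|\rho|=4^{n+1}\}$.

Suppose that (b) holds, with points $(a_z,w^z)$ and a set $\rho(\sigma)$ at each splitting node $\sigma$ of $Z$. Since $\sum_{k\le n}4^k<4^{n+1}$, we can choose, by recursion on $|\sigma|$, disjoint sets $\rho'(\sigma)\subseteq\rho(\sigma)$ of size $2^{|\sigma|}$ whose union $U$ is in $\Sel$. Let $\nu$ map $\rho'(\sigma)$ bijectively onto $2^{|\sigma|}$. Each $U_r$ contains exactly one point $i_\sigma$ of each $\rho'(\sigma)$. By $(*)$, some $U_r$ carries a shadow $w^*$. By Lemma~\ref{basic}\eqref{s4}, there are $m$ and an uncountable $Z'\subseteq Z$ such that $\norm{w^z_i-w^*_i}<\e/2$ whenever $z\in Z'$, $i\in a_z\cap U_r$ and $i\ge m$. As $Z'$ has infinitely many splitting nodes, there are $z,z'\in Z'$ with $i_{z\wedge z'}\ge m$. This point is not a conflict for $z$ and $z'$, a contradiction.

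So (a) holds. There is then $\mathcal A'\subseteq\mathcal A$, with nonmeager projection, in which the number of conflicts between two points is bounded. Removing a relatively open set, we may assume that every nonempty relatively open subset of $\mathcal A'$ has nonmeager projection. Take two points of $\mathcal A'$, possibly equal, with the largest number of conflicts. They have neighbourhoods $O$ and $O'$ in $\mathcal A'$ such that all pairs in $O\times O'$ have these conflicts, and hence no others. The projection of $O'$ is somewhere dense. So for all large $i$ we can pick $(a',w')\in O'$ with $i\in a'$, and we set $w^\e_i=w'_i$. Then $\norm{w_i-w^\e_i}\le\e$ for all $(a,w)\in O$ and all large $i\in a$.

Every infinite set meets comeager many $a\in\Sel$ in an infinite set, and the projection of $O$ is nonmeager. Therefore Lemma~\ref{basic}\eqref{s4} gives
\[
\limsup_{i\in a}\norm{w_i-w_i^\e}\le\e\quad\text{for \emph{all} }(a,w)\in\mathcal A.
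\]
It follows that $\limsup_i\norm{w^\e_i-w^{\e'}_i}\le\e+\e'$. Hence, if $\e_i\to0$ slowly enough through powers of $1/2$, the sequence $(w^{\e_i}_i)$ is asymptotic in norm to $w$ along $a$ for every $(a,w)\in\mathcal A$. By Lemma~\ref{basic}\eqref{s2} it is a shadow of $(v_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifting}]
We may assume $X_0\ne0$. Enumerate a countable dense subset $D$ of the unit ball of $X_0$ with $0\notin D$. Let $\mathcal N$ be the family of infinite $a\subseteq D$ such that $\{v\in a\mid p(v)>\delta\}$ is finite for all $\delta>0$. These are the null sequences in $D$ without repetitions. Since $\mathfrak b>\aleph_1$, any $\aleph_1$ members of $\mathcal N$ are almost contained in a single one. By Lemma~\ref{oneseq}, each $a\in\mathcal N$ has a shadow $w^a\colon a\to B$. Topologize $\mathcal N$ by identifying $a$ with $(a,w^a)$.

Fix $\e>0$. Let $G_n$ be the open set of pairs $\{a,a'\}$ such that $\norm{w^a_v-w^{a'}_v}>\e$ for some $v\in a\cap a'$ of index at least $n$. Apply Lemma~\ref{sharp} with $\V_n=\{G_n\}$. Suppose that (b) holds, with $|Z|=\aleph_1$ and points $a_z$. Take $b\in\mathcal N$ almost containing every $a_z$. There is $n$ such that, for uncountably many $z$, every $v\in a_z$ of index at least $n$ is in $b$ and satisfies $\norm{w^{a_z}_v-w^b_v}<\e/2$. Two of these $z$ have $|z\wedge z'|\ge n$, a contradiction.

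So (a) holds, and one of the pieces $\mathcal N_n$ is cofinal in $\mathcal N$ under almost inclusion. Let $h_\e(v)=w^a_v$ for some $a\in\mathcal N_n$ containing $v$, and $h_\e(v)=0$ if there is none. By cofinality,
\[
\limsup_{v\in a}\norm{h_\e(v)-w^a_v}\le\e\quad\text{for all }a\in\mathcal N.
\]
Hence there are $\delta_n$ decreasing to $0$ such that $\norm{h_{2^{-n}}(v)-h_{2^{-k}}(v)}\le3\cdot2^{-k}$ whenever $k<n$ and $p(v)<\delta_n$. Put $h'(v)=h_{2^{-n}}(v)$ if $\delta_{n+1}\le p(v)<\delta_n$, and $h'(v)=0$ if $p(v)\geq\delta_0$. Then $h'\rs a$ is a shadow of $a$ for every $a\in\mathcal N$.

Finally, for nonzero $v\in X_0$, let $N=\lceil\norm v\rceil$, let $v'$ be the first element of $D$ with $\norm{v'-v/N}<p(v)$, and set $h(v)=Nh'(v')$. This function is Borel, and it is as required by Lemma~\ref{basic}.
\end{proof}

\section{A lifting theorem II: Proofs}\label{s:II}

We now prove Proposition~\ref{local}. All spaces in this section are real. We first enlarge the target, so that operators can be modified coordinate by coordinate.

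Let $\Omega=\NN\times\NN$, and call the first coordinate $|\omega|$ of $\omega\in\Omega$ its \emph{level}. For $D\subseteq\Omega$ and $f\in\ell_\infty(\Omega)$ put
\[
\norm f_D=\lim_n\sup\{|f(\omega)|\mid\omega\in D,\ |\omega|\ge n\},
\]
where $\sup\emptyset=0$. Let $\mathbf Z$ be the quotient of $\ell_\infty(\Omega)$ by the kernel of $\norm\cdot_\Omega$. Choose strictly continuous real-linear functionals $\psi_i$ on $\M(B)$ with $\norm y=\sup_i\psi_i(y)$. One can take the maps $y\mapsto\mathrm{Re}\,\varphi(e_my)$, with $\varphi$ in a countable norming set for $B$. The Borel map $\iota(y)(n,i)=\psi_i((1-e_n)y)$ induces an isometric embedding of $\Q(B)$ into $\mathbf Z$.

A \emph{matrix} on $V\subseteq U$ is an operator $M\colon\ell_\infty(V)\to\mathbf Z$ of the form $(Mt)(\omega)=\lambda_\omega(t)$, where $(\lambda_\omega)$ is bounded in $\ell_1(V)$. For a bounded linear $T\colon\ell_\infty(U)\to\mathbf Z$, let $d(V)$ be the distance from $T\rs\ell_\infty(V)$ to the set of matrices on $V$. Every operator on a finite set is a matrix. So $d$ is monotone and unaffected by finite changes of $V$.

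\begin{lemma}\label{key}
Assume $\OCA$. There is a constant $\theta<1$ with the following property. Let $T\colon\ell_\infty(U)\to\mathbf Z$ be a linear contraction, and let $\mathcal K$ be an uncountable family of disjoint nonempty closed subsets of $2^\NN$. Then there is $K\in\mathcal K$ such that, whenever $V_{j,i}\subseteq U_K$ $(j,i\in\NN)$ are pairwise disjoint, $d(V_{j,i})\le\theta$ for some $j$ and $i$.
\end{lemma}

Fix $T$ and $\mathcal K$ as in the statement, and let $\eta=10^{-7}$. For $\norm s\le1$ choose a representative $T_*s\in[-1,1]^\Omega$ of $Ts$, and let
\[
D(s,\gamma)=\{\omega\mid T_*s(\omega)>1-\gamma\}.
\]
If $s$ and $x$ are contractions with disjoint supports, then $\norm{Ts\pm Tx}\le1$. Therefore
\begin{equation}\label{tight}
\norm{Tx}_{D(s,\gamma)}\le\gamma\qquad\text{and}\qquad D(s,\gamma)\subseteq^*D(s+x,3\gamma),
\end{equation}
where $\subseteq^*$ is inclusion outside finitely many levels.

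\begin{lemma}\label{sigma}
There are $K\in\mathcal K$, Borel functions $F_m\colon\PP(U_K)\to[-1,1]^\Omega$ and a comeager $\G\subseteq\PP(U_K)$ such that for every $a\in\G$ and every contraction $s\in\ell_\infty(U_K)$ there is $m$ with
$\norm{F_m(a)-T1_a}_{D(s,9\eta)}\le20\eta$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of triples $(K,a,D)$, where $K\in\mathcal K$, $a\subseteq U_K$, and $D=D(s,9\eta)$ for a contraction $s\in\ell_\infty(U_K)$. We topologize $Y$ by sending a triple to the tree of $K$, the sets $a$ and $D$, and the point $T_*1_a\in[-1,1]^\Omega$, all with product topologies. Call $(K,a)$ and $(K',a')$ \emph{compatible} if $K\ne K'$ and $a\cap U_{K'}=a'\cap U_K$. This is an open condition, since the trees of $K$ and $K'$ are disjoint from some level on. Let $G_n$ be the open set of pairs of compatible triples such that
\[
|T_*1_a(\omega)-T_*1_{a'}(\omega)|>20\eta\quad\text{for some }\omega\in D\cap D'\text{ with }|\omega|\ge n.
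\]
Apply Lemma~\ref{sharp} with $\V_n=\{G_n\}$. Suppose that (b) holds, with triples $(K_z,a_z,D_z)$, and let $x=\bigcup a_z$. Then $x\cap U_{K_z}=a_z$, so $\norm{T1_x-T1_{a_z}}_{D_z}\le9\eta$ by \eqref{tight}. There is $n$ such that, for uncountably many $z$, we have $|T_*1_x-T_*1_{a_z}|<10\eta$ on the part of $D_z$ of level at least $n$. Two of these $z$ have $|z\wedge z'|\ge n$, a contradiction. Hence $Y=\bigcup Y_m$ with $[Y_m]^2\cap G_m=\emptyset$.

Fix $m$, and $\omega$ with $|\omega|\ge m$. Let $P_K$ be the set of $a$ such that $(K,a,D)\in Y_m$ for some $D\ni\omega$. Let $O_K$ be the set of $a\subseteq U_K$ such that $(K,a)$ is compatible with some $(K',a')$ with $a'\in P_{K'}$. Compatibility with a given $(K',a')$ is a clopen condition on $a$, so $O_K$ is open.

We claim that $P_K\setminus O_K$ is nowhere dense for all but countably many $K$. Otherwise there are finite sets $c\subseteq E\subseteq U$ and $K\ne K'$ such that $P_K\setminus O_K$ and $P_{K'}\setminus O_{K'}$ are dense in the nonempty open subsets of $\PP(U_K)$ and $\PP(U_{K'})$ given by $a\cap E=c$. Pick $a\in P_K\setminus O_K$ with $a\cap E=c$. The set of $a'\subseteq U_{K'}$ with $a'\cap E=c$ and $a'\cap U_K=a\cap U_{K'}$ is open, and it contains $a\cap U_{K'}$. So it meets $P_{K'}$, contradicting $a\notin O_K$.

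Choose $K$ satisfying the claim for all $m$ and $\omega$, and let $\G$ be the complement of the union of the corresponding sets $P_K\setminus O_K$. For each $m$ and $\omega$ with $|\omega|\geq m$, write $O_K$ as a countable disjoint union of clopen sets, each with a single witness $(K',a')$. On each of them let $F_m(\cdot)(\omega)=T_*1_{a'}(\omega)$. Give $F_m$ the value $0$ in all other cases. If $a\in\G$, $(K,a,D)\in Y_m$, $\omega\in D$ and $|\omega|\ge m$, then $a\in O_K$. Since $[Y_m]^2\cap G_m=\emptyset$, we get $|F_m(a)(\omega)-T_*1_a(\omega)|\le20\eta$.
\end{proof}

Fix $K$, $F_m$ and $\G$ as in Lemma~\ref{sigma}.

\begin{lemma}\label{single}
Let $U_K$ be partitioned into sets $V_j$, and let $W_j=\bigcup_{i\ge j}V_i$. There are $j$, a Borel $F\colon\PP(W_j)\to[-1,1]^\Omega$ and a nonempty basic open $O\subseteq\PP(W_j)$ such that, for every contraction $s\in\ell_\infty(V_j)$,
\[
\norm{F(a)-T1_{a\cap V_j}}_{D(s,3\eta)}\le69\eta\quad\text{for comeager many }a\in O.
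\]
\end{lemma}
\begin{proof}
Let $s_j\in\ell_\infty(V_j)$ be any contractions and let $a\in\G$. Apply Lemma~\ref{sigma} to $\sum s_j$. By \eqref{tight}, there is $m$ such that
\begin{equation}\label{allj}
\norm{F_m(a)-T1_{a\cap V_j}}_{D(s_j,3\eta)}\le23\eta\quad\text{for all }j.
\end{equation}
We claim that there are $j$, a set $a^-\subseteq U_K\setminus W_j$, and nonempty basic open sets $O'\subseteq\PP(V_j)$ and $O''\subseteq\PP(W_{j+1})$ with the following property. For every contraction $s\in\ell_\infty(V_j)$, for comeager many $b\in O'$, for comeager many $c\in O''$,
\begin{equation}\label{iter}
\norm{F_j(a^-\cup b\cup c)-T1_b}_{D(s,3\eta)}\le23\eta.
\end{equation}

Suppose not. We construct $s_j$, sets $a_j\subseteq V_j$, nonempty basic open sets $O_j\subseteq\PP(W_j)$, and countable families $\mathcal U_j$ of dense open subsets of $O_j$. Start with $O_0=\PP(U_K)$ and $\bigcap\mathcal U_0\subseteq\G$. At stage $j$, first shrink $O_j$ so that it lies inside a member of $\mathcal U_j$ selected by bookkeeping. Write $O_j=O'\times O''$ and $a^-=\bigcup_{i<j}a_i$. There is $s_j$ such that, for nonmeager many $b\in O'$, the Borel set of $c\in O''$ violating \eqref{iter} is nonmeager. By the Kuratowski--Ulam theorem we can choose such a $b=a_j$ at which all members of $\mathcal U_j$ have dense sections in $O''$. Let $O_{j+1}\subseteq O''$ be a basic open set in which the violating $c$ are comeager. Let $\mathcal U_{j+1}$ consist of the traces of those sections on $O_{j+1}$, together with countably many dense open sets whose intersection contains only violating $c$.

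The bookkeeping ensures that every open set introduced is eventually selected, through one of its sections. Let $a=\bigcup a_j$. Basic open sets are closed, so $a\cap W_j\in O_j$ for all $j$, and hence $a\cap W_j\in\bigcap\mathcal U_j$. Thus $a\in\G$, and for each $m$ the inequality in \eqref{allj} fails at $j=m$. This proves the claim.

Let $F(b\cup c)=F_j(a^-\cup b\cup c)$ and $O=O'\times O''$. Fix $s$ and put $D=D(s,3\eta)$. The set of $(b,c,c')\in O'\times O''\times O''$ with $\norm{F(b\cup c)-F(b\cup c')}_D\le46\eta$ is Borel, so it is comeager by \eqref{iter} and the Kuratowski--Ulam theorem. Hence, for comeager many $(b,c)\in O$, there is $c'$ which satisfies both this inequality and \eqref{iter}. The lemma follows.
\end{proof}

The next lemma holds in $\ZFC$. The point is that the family of matrices does not depend on $D$.

\begin{lemma}\label{linear}
Let $W$ be countable, $T'\colon\ell_\infty(W)\to\mathbf Z$ a linear contraction, $F\colon\PP(W)\to[-1,1]^\Omega$ Borel, $O\subseteq\PP(W)$ nonempty and basic open, and $0<\delta<1$. There is a countable family of matrices on $W$, of norm at most $11$, with the following property. If $D\subseteq\Omega$ and $\norm{F(a)-T'1_a}_D\le\delta$ for comeager many $a\in O$, then some $M$ in the family satisfies $\norm{(T'-M)t}_D\le12000\,\delta$ for all contractions $t$.
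\end{lemma}
\begin{proof}
Our matrices will agree with $T'$ on the finitely many coordinates which determine $O$. Removing these coordinates, and subtracting a fixed vector from $F$, we may assume that $O=\PP(W)$ and that $F$ takes values in $[-2,2]^\Omega$.

For finite $c\subseteq E\subseteq W$ let $O_{E,c}=\{a\mid a\cap E=c\}$. For each $\omega$ choose $\beta_\omega\in\RR$ and $\lambda_\omega\in\ell_1(W\setminus E)$ minimizing, up to $\delta$, the least $\rho$ such that
\begin{equation}\label{err}
|F(a)(\omega)-\beta_\omega-\lambda_\omega(1_a)|\le\rho\quad\text{for comeager many }a\in O_{E,c}.
\end{equation}
Comparison with the zero function gives $\rho\le3$, so $\norm{\lambda_\omega}_1\le10$. Let $M_{E,c}$ agree with $T'$ on $E$ and have rows $\lambda_\omega$ on $W\setminus E$. Its norm is at most $11$.

Fix $D$ as in the statement. Let $\G'$ be a dense $G_\delta$ set, invariant under finite changes, on which $F$ is continuous and $\norm{F(a)-T'1_a}_D\le\delta$. The disjoint pairs $(u,v)$ of subsets of $W$ form the compact space $3^W$, and the maps to $u$, $v$ and $u\cup v$ are continuous and open. So $\norm{F(u)+F(v)-F(u\cup v)}_D\le3\delta$ for comeager many pairs. By the Baire category theorem there are $N$ and a basic open subset of $3^W$, determined by a finite set $E$, in which comeager many pairs satisfy
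\begin{equation}\label{unif}
|F(u)(\omega)+F(v)(\omega)-F(u\cup v)(\omega)|\le4\delta\quad\text{for all }\omega\in D\text{ with }|\omega|\ge N.
\end{equation}
Choose $(u^*,v^*)$ such that all its finite modifications off $E$ satisfy \eqref{unif} and $a^*=u^*\cup v^*\in\G'$. Let $c=a^*\cap E$ and $M=M_{E,c}$.

Fix $\omega\in D$ with $|\omega|\ge N$. For a finite $S\subseteq W\setminus E$ and $u\subseteq S$, put $g(u)=F((a^*\setminus S)\cup u)(\omega)$. Let $u,v\subseteq S$ be disjoint. Apply \eqref{unif} to the four modifications of $(u^*,v^*)$ whose traces on $S$ are $(u,v)$, $(u,\emptyset)$, $(\emptyset,v)$ and $(\emptyset,\emptyset)$. In the alternating sum all terms other than values of $g$ cancel, and we get
\[
|g(u\cup v)-g(u)-g(v)+g(\emptyset)|\le16\delta.
\]
By Theorem~\ref{KR} there is $\lambda^S\in\ell_1(S)$ with $|g(u)-g(\emptyset)-\lambda^S(1_u)|\le720\delta$. The norms of the $\lambda^S$ are bounded. Let $\lambda\in\ell_1(W\setminus E)$ be a pointwise cluster point as $S$ exhausts $W\setminus E$. Then
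\[
|F(a)(\omega)-F(a^*)(\omega)-\lambda(1_a-1_{a^*})|\le1440\delta
\]
for all finite modifications $a$ of $a^*$ off $E$. By continuity this holds for all $a\in\G'\cap O_{E,c}$. Hence \eqref{err} holds with $\rho=1441\delta$ and, again by continuity, it holds at every point of $\G'\cap O_{E,c}$. Therefore
\[
\norm{(T'-M)(1_a-1_{a'})}_D\le2884\delta\quad\text{for }a,a'\in\G'\cap O_{E,c}.
\]
Split a subset of $W\setminus E$ along the even and the odd intervals given by Proposition~\ref{tal}. This shows that its indicator is a sum of two such differences. Every contraction is a difference of two elements of the closed convex hull of the indicators, and $T'-M$ vanishes on $\ell_\infty(E)$. So $\norm{(T'-M)t}_D\le4\cdot2884\delta$ for all contractions $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Take $K$ from Lemma~\ref{sigma}, and let the sets $V_{j,i}$ be given. Partition $U_K$ into sets $V_j\supseteq\bigcup_iV_{j,i}$, and take $j$ from Lemma~\ref{single}. Apply Lemma~\ref{linear} with $T't=T(t\rs V_j)$ and $\delta=69\eta$. We get matrices $M_i$ on $V_j$, for $i\in\NN$, of norm at most $11$, such that for every contraction $s\in\ell_\infty(V_j)$ there is $i$ with
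\begin{equation}\label{list}
\norm{(T-M_i)t}_{D(s,3\eta)}\le1/4\quad\text{for all contractions }t\in\ell_\infty(V_j).
\end{equation}
There is $i$ such that $\norm{(T-M_i)s}_{D(s,\eta)}\le1/4$ for all contractions $s\in\ell_\infty(V_{j,i})$. Otherwise pick a counterexample $s_i$ for each $i$, and let $s=\sum s_i$. By \eqref{tight}, $D(s_i,\eta)\subseteq^*D(s,3\eta)$ for all $i$. This contradicts \eqref{list} with $t=s_i$.

Fix such an $i$, let $\e=\eta/22$, and let $s\in\ell_\infty(V_{j,i})$ be a contraction. The following estimates hold up to errors which vanish as the level grows. On $D(s,\eta)$ we have $M_is\ge1/2$, so $Ts-\e M_is\le1-\e/2$. Off $D(s,\eta)$ we have $Ts-\e M_is\le1-\eta+11\e=1-\eta/2$. The same applies to $-s$. Hence $d(V_{j,i})\le1-\eta/44$, and we take this number as $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
View $T$ as a map into $\mathbf Z$. Suppose that $d(U_r)=0$, and take matrices $M_n$ on $U_r$ whose distances $\e_n$ from $T$ tend to $0$. Then $T1_a=\pi(y)$ if and only if $\norm{\iota(y)-M_n1_a}_\Omega\le\e_n$ for all $n$, which is a Borel condition. So we look for $r$ with $d(U_r)=0$.

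Let $R\subseteq2^\NN$ be uncountable, and call a closed set \emph{large} if it meets $R$ in an uncountable set. Suppose that
\begin{itemize}
\item[$(\dagger)$] every large set contains uncountably many disjoint large sets.
\end{itemize}
Fix $\theta'\in(\theta,1)$. We show that every large $K$ contains a large $K'$ with $d(U_{K'})\le\theta'd(U_K)$. We may assume that $d(U_K)>0$. Choose a matrix $M$ on $U_K$ whose distance $\rho$ from $T$ is at most $(\theta'/\theta)d(U_K)$. Apply Lemma~\ref{key} to $(T-M)/\rho$ on $\ell_\infty(U_K)$ and to an uncountable disjoint family of large subsets of $K$. Inside the set it provides, take disjoint large sets $K_{j,i}$. The sets $U_{K_{j,i}}$ become disjoint after finite changes. So $d(U_{K_{j,i}})\le\theta\rho$ for some $j$ and $i$, as required. Iterating, we get a decreasing sequence of large sets $K_n$ with $d(U_{K_n})\to0$.

The set $R=2^\NN$ satisfies $(\dagger)$, and any $r\in\bigcap K_n$ has $d(U_r)=0$.

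Now assume $\MA$. Then every $R$ of size $\aleph_1$ satisfies $(\dagger)$. Indeed, let $K$ be large and let $f\colon K\cap R\to2^\NN$ have $\aleph_1$ uncountable fibres. All subsets of $R$ are relatively Borel (\cite{MS}), so $f$ extends to a Borel function on $K$. Each fibre of the extension is a continuous image of a closed subset of $\NN^\NN$. Since $\mathfrak b>\aleph_1$, its trace on $R$ is covered by countably many of its compact subsets, and one of these is large if the trace is uncountable. This proves $(\dagger)$. As each $K_n$ meets $R$, no $R$ of size $\aleph_1$ is contained in $\{r\mid d(U_r)\ge\e\}$ for $\e>0$. So $d(U_r)=0$ for all but countably many $r$.
\end{proof}

\section{Consequences: The decomposition}\label{s:dec}

\begin{theorem}\label{dec}
Assume $\OCA$. Every operator $T$ as in Notation~\ref{not} is uniquely the sum of a topologically trivial operator $T_\tp$ and a singular operator $T_\sg$. If $c\norm\xi\le\norm{T\xi}\le C\norm\xi$ for all $\xi$, then the same holds for $T_\tp$.
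\end{theorem}
\begin{proof}
Uniqueness follows from Lemma~\ref{zero}. Take $h$ from Theorem~\ref{lifting}. Let $u,v\in X_0$ tend strictly to $0$ within a bounded set. By Lemma~\ref{basic}, for each scalar $\lambda$,
\begin{gather}
\norm{h(u+\lambda v)-h(u)-\lambda h(v)}\to0,\qquad p(h(v))\to0,\label{h1}\\
c\norm v-o(1)\le\norm{h(v)}\le C\norm v+o(1).\label{h2}
\end{gather}

\emph{Definition of $T_\tp$.} Call a bounded, strictly convergent sequence $(x_j)$ in $X_0$ \emph{fast} if for all $j<k<l$,
\[
\norm{h(x_l-x_j)-h(x_l-x_k)-h(x_k-x_j)}\le2^{-j}\quad\text{and}\quad p(h(x_k-x_j))\le2^{-j}.
\]
By \eqref{h1}, every bounded strictly convergent sequence in $X_0$ has a fast subsequence. In particular, each $x\in X$ is the limit of a fast subsequence of $(e_nx)$. For a fast sequence put $y_j=\sum_{i<j}h(x_{i+1}-x_i)$. Splitting off one increment at a time, from the left, we get
\begin{equation}\label{tele}
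\norm{y_k-y_j-h(x_k-x_j)}\le2^{1-j}\quad\text{for }j<k.
\end{equation}
So $(y_j)$ is bounded and converges strictly to some $y\in\M(B)$. If $x_j\to x$, we set $T_\tp x=\pi(y)$.

Let $(x'_j)$ be another fast sequence with limit $x$, and let $u_j=x_j-x'_j$. This is a null sequence. By \eqref{h1} and \eqref{tele},
\[
\sup_{k>j}\norm{(y_k-y_j)-(y'_k-y'_j)-h(u_k)+h(u_j)}\to0\quad\text{as }j\to\infty.
\]
Letting $k\to\infty$, we see that $y-y'$ is the norm limit of the elements $y_j-y_j'-h(u_j)$ of $B$. So $T_\tp$ is well defined. Constant sequences show that it vanishes on $X_0$. It is linear, since by passing to a common subsequence we can make the errors in \eqref{h1} summable along the increments. With $x_j=e_{n_j}x$, \eqref{h2} and \eqref{tele} give $\norm{\pi(y)}\le\liminf_k\norm{y_k-y_j}\le C\norm x+o(1)$. Hence $\norm{T_\tp}\le C$. Being fast is a Borel property, so the graph of $T_\tp$ is analytic, and $T_\tp$ is topologically trivial.

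\emph{$T-T_\tp$ is singular.} Every null sequence has a summable subsequence $(v_i)$ for which $p(v_i)$ decreases so quickly that, for every $I$, the partial sums $x_j=\sum_{i\in I,\,i<j}v_i$ form a fast sequence. Then $T_\tp(\sum_{i\in I}v_i)=\pi(\sum_{i\in I}h(v_i))$. So $h$ provides shadows for $T_\tp$ as well as for $T$.

\emph{The lower bound.} Keep the notation $x_j\to x$ and $y_j\to y$. The sequence $y_j-e_jy$ is null in $B$. By Lemma~\ref{blocks} there are an infinite set $a$ and a constant $C'$ such that $\norm{\sum_{j\in I}(y_j-e_jy)}\le C'$ for all finite $I\subseteq a$. Fix $N$. For $I\subseteq a$ of size $N$, let $\bar x_I$, $\bar y_I$ and $\bar e_I$ be the averages of $x_j$, $y_j$ and $e_j$ over $I$. Let $I'\subseteq a$ be a second such set with $\max I<\min I'$, and let $\min I\to\infty$. By \eqref{h1} and \eqref{tele},
\begin{align*}
\norm{h(\bar x_{I'}-\bar x_I)}&=\norm{\bar y_{I'}-\bar y_I}+o(1)\\
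&\le\norm{(\bar e_{I'}-\bar e_I)y}+2C'/N+o(1)\le\norm{\pi(y)}+2C'/N+o(1).
\end{align*}
If $I'$ is far enough beyond $I$, then $\norm{\bar x_{I'}-\bar x_I}\ge\norm{x-\bar x_I}-o(1)\ge\norm{\pi(x)}-o(1)$. Now \eqref{h2} gives $c\norm{\pi(x)}\le\norm{\pi(y)}+2C'/N$, and $N$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the decomposition of Theorem~\ref{dec}. It satisfies \eqref{m2}, and it is linear in $T$ by uniqueness. By Lemma~\ref{basic}\eqref{s1}, $ST$ and $S_\tp T_\tp$ have the same shadows. Their difference is therefore singular, and \eqref{m1} follows.

Next we show that $T$ is singular if and only if it fixes no copy of $\ell_\infty/c_0$. If $T$ is not singular, some null sequence $(v_i)$ has a shadow $(w_i)$ with $\inf\norm{w_i}>0$. Pass to a subsequence on which both sequences are as in Lemma~\ref{blocks}\eqref{b2} and the identity defining a shadow holds. By linearity and density, $T(\sum t_iv_i)=\pi(\sum t_iw_i)$ for all bounded $t$. So $T$ fixes a copy of $\ell_\infty/c_0$. Conversely, let $L\colon\ell_\infty/c_0\to\Q(A)$ be bounded and linear, with $TL$ bounded below. Since $\ell_\infty/c_0=\Q(c_0)$, \eqref{m1} and \eqref{m2} show that $T_\tp L_\tp$ is bounded below. So $T_\tp\ne0$.

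For \eqref{m3}, let $T$ be a surjective isometry. By \eqref{m1} and \eqref{m2}, so is $T_\tp$. Then $W=T_\tp^{-1}T$ is a surjective isometry of $\Q(A)$, and $W-\mathrm{id}=T_\tp^{-1}T_\sg$ is singular. By Kadison's theorem (\cite{Ka}), $W$ is a Jordan $^*$-automorphism multiplied by a unitary, so
\[
W(\xi\zeta^*\xi)=W(\xi)W(\zeta)^*W(\xi)\quad\text{for all }\xi,\zeta.
\]
Suppose that $Wx-\pi(x)=\pi(y)\ne0$. Choose pairwise orthogonal elements $g_k=e_{n_k}-e_{m_k}$, with $m_k<n_k$ and $m_k\to\infty$, such that $\norm{g_ky^*g_k}\ge\norm{\pi(y)}/2$. The sequences $(g_k)$ and $(g_kx^*g_k)$ are null. Since $W-\mathrm{id}$ is singular, there is an infinite $I$ such that $W$ fixes the images of $g=\sum_{k\in I}g_k$ and of $\sum_{k\in I}g_kx^*g_k$. We may take $I$ so sparse that the terms $g_kx^*g_l$ and $g_ky^*g_l$, for distinct $k,l\in I$, have summable norms. Then $W$ fixes $\pi(gx^*g)$, and the identity above gives $\pi(gy^*g)=0$. But $\norm{\pi(gy^*g)}=\limsup_{k\in I}\norm{g_ky^*g_k}>0$. Hence $W=\mathrm{id}$.
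\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
Replace $T$ by $T_\tp$. If $T$ is invertible, then $(T^{-1})_\tp$ is the inverse of $T_\tp$. For operator spaces, note that $M_k(\Q(A))=\Q(M_k(A))$, that $\mathrm{id}_{M_k}\otimes T_\tp$ is topologically trivial, and that $\mathrm{id}_{M_k}\otimes T_\sg$ is singular. So $(\mathrm{id}_{M_k}\otimes T)_\tp=\mathrm{id}_{M_k}\otimes T_\tp$, and Theorem~\ref{main}\eqref{m2} applies for every $k$.
\end{proof}

\section{Consequences: The singular part under Martin's Axiom}\label{s:MA}

The proof of the next theorem realizes the given elements as sums along branches of a tree. Koszmider and Rojek (\cite{KoRo}) use Martin's Axiom in a similar way to move copies of $c_0(\kappa)$ inside $\ell_\infty/c_0$.

\begin{theorem}\label{c0}
Assume $\OCA$ and $\MA$, and let $S$ be a singular operator as in Notation~\ref{not}. Let $x_\alpha\in X$, for $\alpha<\omega_1$, satisfy $\norm{\pi(\sum t_\alpha x_\alpha)}\le\max|t_\alpha|$ for all finitely supported real $t$. Then $Sx_\alpha=0$ for all but countably many $\alpha$.
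\end{theorem}
\begin{proof}
Since $\mathfrak b>\aleph_1$, after passing to a subsequence of $(e_n)$ there are $n_\alpha$ such that $\norm{e_nx_\alpha(1-e_{n+1})}$ and $\norm{(1-e_{n+1})x_\alpha e_n}$ are at most $2^{-n}$ for $n\ge n_\alpha$. For $1\le m<m'$ let $g_{m,m'}=e_{m'+1}-e_{m-1}$. If $m>n_\alpha$, then $v=(e_{m'}-e_m)x_\alpha$ satisfies
\begin{equation}\label{band}
\norm{v-g_{m,m'}vg_{m,m'}}\le2^{2-m}.
\end{equation}
Fix distinct $r_\alpha\in2^\NN$ and a countable dense $D\subseteq X_0$ containing $0$. A \emph{block} is a tuple $(m,m',k,v)$, with $1\le m<m'$ and $v\colon2^k\to D$, such that
\[
\Big\lVert\sum_\sigma t_\sigma v_\sigma\Big\rVert\le5\ \text{ for all }t_\sigma\in[-1,1],\qquad\sum_\sigma\norm{v_\sigma-g_{m,m'}v_\sigma g_{m,m'}}\le12m2^{-m}.
\]
A finite $F\subseteq\omega_1$ is \emph{acceptable at $m$} if $|F|\le m$, $n_\alpha<m$ for all $\alpha\in F$, and $\norm{(1-e_m)\sum_{\alpha\in F}t_\alpha x_\alpha}\le2$ for all $t_\alpha\in[-1,1]$. Every finite set is acceptable at all large $m$.

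A condition consists of a finite sequence of blocks $(m_i,m_{i+1},k_i,v^i)_{i<n}$, with $m_0=1$ and $k_i$ strictly increasing, and a set $F$ acceptable at $m_n$. An extension of it enlarges $F$ and appends blocks satisfying
\begin{equation}\label{ext}
\norm{v^i_{r_\alpha\rs k_i}-(e_{m_{i+1}}-e_{m_i})x_\alpha}\le2^{-m_i}\quad\text{for all }\alpha\text{ in the old set }F.
\end{equation}

Consider two conditions with the same blocks, ending at $m$, and with sets $F$ and $F'$. Let $F''\supseteq F\cup F'$ be finite, and choose $m'>m$ at which it is acceptable. Choose a large $k$ such that the nodes $r_\alpha\rs k$, for $\alpha\in F\cup F'$, are distinct. Define $v$ at these nodes according to \eqref{ext}, and let it vanish elsewhere. We have $|F\cup F'|\le2m$ and $e_{m'}-e_m=e_{m'}(1-e_m)$. So acceptability of $F$ and $F'$, together with \eqref{band}, shows that $(m,m',k,v)$ is a block. Appending it, with the set $F''$, gives a common extension. Thus the poset is $\sigma$-linked. The same step shows that, for all $\alpha$ and $n$, the conditions containing $\alpha$ and having at least $n$ blocks are dense.

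By $\MA$ there is an infinite sequence of blocks such that, for every $\alpha$, the inequality in \eqref{ext} holds for all large $i$. Let $U=\{(i,\sigma)\mid\sigma\in2^{k_i}\}$ and $\nu(i,\sigma)=\sigma$. The elements $g_{m_i,m_{i+1}}$ and $g_{m_j,m_{j+1}}$ are orthogonal when $|i-j|\ge4$. Hence $(v^i_\sigma)_{(i,\sigma)\in U}$ is a summable null sequence. By \eqref{ext}, its sum over $U_{r_\alpha}$ equals $x_\alpha$ modulo $X_0$. Apply Proposition~\ref{local} to $t\mapsto S(\sum t_{i,\sigma}v^i_\sigma)$. For all but countably many $\alpha$, the hypothesis of Lemma~\ref{zero} holds with $a=U_{r_\alpha}$, and so $Sx_\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainMA}]
For (1), apply Theorem~\ref{c0} to $T_\sg$ and a multiple of the unit vector basis of a copy of $c_0(\omega_1)$.

For (2), take $X_0=\bigoplus E_n$ in Theorem~\ref{dec}. Let $\mathcal I$ be the ideal of sets $a$ such that $T_\sg$ vanishes on all elements supported on $a$. Suppose that the sets $a_\alpha\notin\mathcal I$, for $\alpha<\omega_1$, are almost disjoint. Choose contractions $x_\alpha$ supported on $a_\alpha$ with $T_\sg x_\alpha\ne0$. These contradict Theorem~\ref{c0}.
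\end{proof}

\section{Consequences: Linear embeddings of coronas}\label{s:emb}

\begin{proof}[Proof of Corollary~\ref{nonemb}]
We start with an estimate in the target. Let $B$ be $\mathcal K(H)$ or $\bigoplus M_n$, let $(w_i)$ be a sequence in $B$ bounded by $C$, and let $N\ge1$. Pass to a subsequence converging in the weak operator topology. We can then find $i_1<\dots<i_{2N}$ and increasing finite rank projections $P_j$ such that $y_j=w_{i_{2j}}-w_{i_{2j-1}}$ is within $1/N$ of
\[
(P_{j+1}-P_j)y_jP_{j+1}+P_jy_j(P_{j+1}-P_j).
\]
The first summands have orthogonal ranges, and so do the adjoints of the second ones. Hence $\norm{\sum_{j\le N}y_j}\le4C\sqrt N+1$. If $B=\bigoplus M_n$, we take the $P_j$ central and get the better bound $2C+1$.

Next consider the domain. Let $q=2$ if $A=\mathcal K(H)$, and $q=1$ if $A$ is $C_0(\RR)$ or $C([0,1])\otimes\mathcal K(H)$. With the usual approximate identities, for every $n$ there is a sequence $(v_i)$ in $A$ which is isometrically equivalent to the basis of $\ell_q$ and satisfies $e_nv_i=v_ie_n=0$. For $\mathcal K(H)$ take the matrix units in one row. In the other cases use that $C([0,1])$ contains $\ell_1$.

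Suppose that $T\colon\Q(A)\to\Q(B)$ is bounded below by $c>0$, and take $h$ from Theorem~\ref{lifting}. Fix $N$, and choose $(v_i)$ as above for a large $n$. By \eqref{h2}, the elements $w_i=h(v_i)$ are bounded by $C=\norm T+1$. By \eqref{h1} and \eqref{h2}, for all $i_1<\dots<i_{2N}$,
\[
\Big\lVert\sum_{j\le N}(w_{i_{2j}}-w_{i_{2j-1}})\Big\rVert\ge c(2N)^{1/q}-1.
\]
For large $N$ this contradicts the bound $2C+1$ when $q=2$ and $B=\bigoplus M_n$. It contradicts the bound $4C\sqrt N+1$ when $q=1$ and $B=\mathcal K(H)$.
\end{proof}

\section{Open questions}\label{s:open}

Martin's Axiom was used only for the last assertion of Proposition~\ref{local} and for the poset in Theorem~\ref{c0}. We do not know how to avoid it there.

\begin{question}
Does Theorem~\ref{mainMA} follow from $\OCA$ alone?
\end{question}

The function $h$ which induces $T_\tp$ is only asymptotically linear, and we have not shown that it can be chosen linear. This is an Ulam stability problem.

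\begin{question}
For which $A$ and $B$ does every topologically trivial operator $\Q(A)\to\Q(B)$ lift to a bounded linear map $\M(A)\to\M(B)$ which is strictly continuous on bounded sets?
\end{question}

Theorem~\ref{main} applies to operators defined on any quotient of $\Q(A)$, by composing with the quotient map. In the target, however, we used that the norm of $\Q(B)$ is a decreasing limit of lower semicontinuous seminorms.

\begin{question}
Under the Proper Forcing Axiom, does Theorem~\ref{main} have an analogue for operators into $\M(B)/J$, where $J\supseteq B$ is a norm-closed ideal which is Borel in the strict topology?
\end{question}

\end{document}
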